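\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{theorem}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Scale-invariant almost Morawetz estimates and a nearly sharp spacetime bound for the radial cubic nonlinear Schr{\"o}dinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent \textbf{Abstract:} We show that every radial solution of the defocusing cubic Schr{\"o}dinger equation on $\mathbf{R}^{2}$ with mass at most $M$, $M \geq 2$, satisfies $\iint |u|^{4} \, dx \, dt \leq C M^{3/2} \log M$. The exponent $3/2$ is optimal. The proof uses no compactness argument. It rests on two almost Morawetz estimates at the $L^{2}$ scaling, which are built from the scattering transform of the one dimensional cubic equation in the variable $\log |x|$.

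\section{Introduction}
This paper concerns the defocusing cubic equation in the plane,
\begin{equation}\label{nls}
\aligned
i u_{t} + \Delta u &= |u|^{2} u, \\
u(0,x) &= u_{0}(x) \in L^{2}(\mathbf{R}^{2}).
\endaligned
\end{equation}
Its mass and energy are
$$M(u) = \int |u|^{2} dx, \qquad E(u) = \frac{1}{2} \int |\nabla u|^{2} dx + \frac{1}{4} \int |u|^{4} dx.$$
Both are conserved. The scaling symmetry of (\ref{nls}) preserves $M(u)$ and $\| u \|_{L^{4}_{t,x}}$. By \cite{CW}, there is a unique maximal solution that is locally in $C_{t} L^{2}_{x} \cap L^{4}_{t,x}$. It is global and scatters if its $L^{4}_{t,x}$ norm is finite, and for small data $\| u \|_{L^{4}_{t,x}} \lesssim \| u_{0} \|_{L^{2}}$.

For large data one needs an a priori estimate, and the classical ones (energy, virial and Morawetz) all require derivatives of $u_{0}$. Truncating them in frequency gave global solutions in $H^{s}$ for $s > 3/5$ \cite{B}, $s > 4/7$ \cite{CKSTT}, $s > 2/5$ \cite{CGT1}, $s > 1/3$ \cite{CR} and $s > 1/4$ \cite{D1}. The last three results use almost Morawetz estimates, which are Morawetz estimates for a smoothed solution with an error term. The endpoint was reached by another method.

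\begin{theorem}\label{known}
Every solution of (\ref{nls}) is global, and $\| u \|_{L^{4}_{t,x}(\mathbf{R} \times \mathbf{R}^{2})}$ is bounded by some function of the mass.
\end{theorem}

\noindent This is due to Killip, Tao and Visan \cite{KTV} for radial data and to Dodson \cite{D2} in general; see \cite{W} for a recent new proof. The arguments of \cite{KTV} and \cite{D2} rule out a minimal counterexample that is obtained by compactness. They do not say how large the function is. Let
$$\mathcal{S}(M) = \sup \Big\{ \int_{\mathbf{R}} \int_{\mathbf{R}^{2}} |u|^{4} dx \, dt \; : \; u_{0} \text{ radial}, \; M(u_{0}) \leq M \Big\}.$$
We know of no explicit upper bound for $\mathcal{S}(M)$ in the literature. For comparison, Tao's bound \cite{T} for the radial energy-critical equation is exponential in a power of the energy. A lower bound follows from the virial identity.

\begin{proposition}\label{lower}
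$\mathcal{S}(M) \gtrsim M^{3/2}$ for $M \geq 1$.
\end{proposition}

\noindent \emph{Proof:} Let $u_{0} = (M/\pi)^{1/2} e^{-|x|^{2}/2}$. Then $E(u_{0}) \lesssim M^{2}$ and $\int |x|^{2} |u(t)|^{2} dx = M + 8 E(u_{0}) t^{2}$. For $|t| \leq M^{-1/2}$, half of the mass therefore lies in a ball whose radius does not depend on $M$. By H{\"o}lder's inequality, $\int |u(t)|^{4} dx \gtrsim M^{2}$ at these times. $\Box$\vspace{5mm}

\noindent Our result is that this example is extremal up to a logarithm.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. If $M \geq 2$ and $u_{0} \in L^{2}(\mathbf{R}^{2})$ is radial with $M(u_{0}) \leq M$, then the solution of (\ref{nls}) is global and
\begin{equation}\label{bound}
\int_{\mathbf{R}} \int_{\mathbf{R}^{2}} |u(t,x)|^{4} dx \, dt \leq C M^{3/2} \log M.
\end{equation}
Hence $M^{3/2} \lesssim \mathcal{S}(M) \lesssim M^{3/2} \log M$.
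\end{theorem}

\noindent Together with the small data theory, this shows that all radial solutions of (\ref{nls}) obey the Strichartz inequality of the free equation,
$$\| u \|_{L^{4}_{t,x}(\mathbf{R} \times \mathbf{R}^{2})} \leq C \| u_{0} \|_{L^{2}(\mathbf{R}^{2})},$$
with a constant that does not depend on the data. Theorem \ref{known} is not used, so we also obtain a short new proof of its radial case. Radial symmetry is essential to the method, and we prove no bound for general data. We do not know whether the logarithm can be removed.

The idea is to truncate the virial identity in the spectrum of the generator of dilations, which is a scale-invariant operation. For radial functions this is a frequency truncation in the variable $y = \log |x|$. A linear truncation produces a large commutator with the nonlinearity. In the variable $y$, however, the leading part of (\ref{nls}) is the integrable cubic equation on the line. We therefore truncate by means of the Riccati equation of its Lax operator, and the leading part of the commutator disappears.

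Several ingredients are known from other settings. Bounded functions of the generator of dilations are standard propagation observables; see for example \cite{S}. The Lax pair is that of Zakharov and Shabat \cite{ZS}. Its transmission coefficient was used to construct low regularity conserved quantities on the line in \cite{KVZ} and \cite{KT}, and the associated local conservation laws were used to prove local smoothing in \cite{HKV}. Proposition \ref{inter} is modeled on the one dimensional interaction Morawetz estimate of \cite{CGT2} and \cite{PV}.

In $\S 2$ we define modified mass and momentum densities. In $\S 3$ we compute their evolution under (\ref{nls}). The two almost Morawetz estimates are proved in $\S 4$, and they are combined in $\S 5$ to give Theorem \ref{main}.

\section{Modified Mass and Momentum}
Until the last step of $\S 5$, $u_{0}$ is a radial Schwartz function with $M(u_{0}) \leq M$. By conservation of energy and persistence of regularity and decay, $u$ is then global and is a smooth function of $t$ with values in the Schwartz class. Put
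$$y = \log |x|, \qquad u(t,x) = \sqrt{2} \, q(t,y), \qquad v = e^{y} q, \qquad w = e^{-2y}.$$
A prime denotes $\partial_{y}$, and integrals in $y$ are over $\mathbf{R}$. Since $\Delta = w \partial_{y}^{2}$ on radial functions, (\ref{nls}) becomes
\begin{equation}\label{veq}
v_{t} = i w (v'' - 2 v' + v - 2 |v|^{2} v).
\end{equation}
Moreover,
\begin{equation}\label{norms}
\int |v|^{2} dy = \frac{M(u)}{4 \pi} \leq M, \qquad \int |v|^{4} w \, dy = \frac{1}{8 \pi} \int |u|^{4} dx.
\end{equation}
As $y \to +\infty$, $v$ and its derivatives decay faster than any exponential. As $y \to -\infty$ they are $O(e^{y})$, and $v' - v = e^{y} q' = O(e^{3y})$. Statements of this kind are locally uniform in $t$ and serve only to justify the calculations. All other implicit constants are absolute.

Throughout, $\| f \|_{r}$ denotes the norm of the \emph{weighted} space $L^{r}(\mathbf{R}, w \, dy)$. For $\re \mu > 0$ let
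$$R_{\mu} f(y) = (\partial_{y} + \mu)^{-1} f(y) = \int_{0}^{\infty} e^{-\mu z} f(y - z) \, dz.$$
Since $w$ is decreasing, Minkowski's inequality gives
\begin{equation}\label{res}
\| R_{\mu} f \|_{r} \leq \mu^{-1} \| f \|_{r}, \qquad \mu > 0, \quad 1 \leq r \leq \infty.
\end{equation}

For $\re \lambda > 0$, define $m = m_{\lambda}(t,y)$ by the Riccati equation
\begin{equation}\label{ric}
m' + \lambda m = v - \bar{v} m^{2}, \qquad m(t, -\infty) = 0.
\end{equation}
For real $\lambda$, the function $\lambda m$ is a nonlinear truncation of $v$ to frequencies below $\lambda$. Define $\rho$ and the real functions $a$, $p$ by
$$\rho = \frac{|m|^{2}}{1 - |m|^{2}}, \qquad v \bar{m} = a + i p.$$
We call $\rho$ and $p$ the modified mass and momentum densities. By (\ref{ric}), $(|m|^{2})' = 2a(1 - |m|^{2}) - 2 |m|^{2} \re \lambda$. So wherever $|m| < 1$,
\begin{equation}\label{rho}
\rho' = 2 (1 + \rho)(a - \rho \re \lambda).
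\end{equation}

\begin{lemma}\label{exist}
Equation (\ref{ric}) has a unique solution on $\mathbf{R}$, and $\sup_{y} |m| < 1$. It is smooth in $(t,y)$ and holomorphic in $\lambda$. Both $m$ and $m_{t}$ are $O(e^{y})$ as $y \to -\infty$ and $O(e^{-y \re \lambda})$ as $y \to +\infty$.
\end{lemma}

\noindent \emph{Proof:} If $\int_{-\infty}^{y_{0}} |v| \, dy \leq 1/4$, then $m \mapsto R_{\lambda}(v - \bar{v} m^{2})$ is a contraction on the unit ball of $L^{\infty}(-\infty, y_{0}]$, and its fixed point satisfies $|m| \leq 1/2$. By (\ref{rho}), $(\log(1 + \rho))' \leq 2|v|$, which is integrable. Hence $|m|$ stays away from $1$ and the solution extends to $\mathbf{R}$. The dependence on $t$ and $\lambda$ is inherited from the contraction and from the differential equation. Let
$$\mathcal{L} = \partial_{y} + \lambda + 2 \bar{v} m.$$
Differentiating (\ref{ric}) in $t$ gives
\begin{equation}\label{mt}
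\mathcal{L} m_{t} = v_{t} - \bar{v}_{t} m^{2}.
\end{equation}
Thus $|m| \leq 2 R_{\re \lambda} |v|$ and $|m_{t}| \leq 2 e^{2 \int |v| dy} R_{\re \lambda} |v_{t}|$, which gives the decay. $\Box$

\begin{lemma}\label{basic}
Let $\lambda > 0$ and $\sigma = (1 + \rho)|m|$. Then
\begin{equation}\label{l1}
\int \rho \, dy \leq \frac{M}{\lambda^{2}}, \qquad \int |v m| \, dy \leq \frac{M}{\lambda}, \qquad \| m \|_{\infty} + \| R_{\lambda} v \|_{\infty} \lesssim \Big( \frac{M}{\lambda} \Big)^{1/2},
\end{equation}
\begin{equation}\label{sigma}
\| \sigma \|_{4} \leq \lambda^{-1} \| v \|_{4}.
\end{equation}
Also $|m| \leq \sigma$ and $\rho \leq \min(\sigma, \sigma^{2})$.
\end{lemma}

\noindent \emph{Proof:} The last statement follows from $\rho = \sigma |m|$ and $|m| \leq \min(1, \sigma)$. Divide (\ref{rho}) by $1 + \rho$ and integrate. For all $\lambda$ with $\re \lambda > 0$ this gives
\begin{equation}\label{repart}
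\re \int \bar{v} m \, dy = \re \lambda \int \rho \, dy.
\end{equation}
Since $\int |vm| \, dy \leq M^{1/2} (\int \rho \, dy)^{1/2}$, the first two bounds in (\ref{l1}) follow. The third follows from $|m| \leq 2 R_{\lambda} |v|$ and the Cauchy--Schwarz inequality.

Next, $\sigma^{2} = \rho + \rho^{2}$, so (\ref{rho}) implies $\rho' \leq 2 |v| \sigma - 2 \lambda \sigma^{2}$. Multiply by $\sigma^{2} w$ and integrate. The left side becomes $2 \int (\rho^{2}/2 + \rho^{3}/3) w \, dy \geq 0$. Hence $\lambda \| \sigma \|_{4}^{4} \leq \| v \|_{4} \| \sigma \|_{4}^{3}$. $\Box$\vspace{5mm}

\noindent Let $P_{\lambda}(t) = \int p \, dy$. The bound $|P_{\lambda}| \leq M/\lambda$ is not summable in $\lambda$, but there is cancellation.

\begin{lemma}\label{sum}
For $\mu \geq 1$, $\sum_{k \geq 0} |P_{\mu + 1 + 2k}(t)| \leq \pi M/4$.
\end{lemma}

\noindent \emph{Proof:} The function $\Phi(\lambda) = \int \bar{v} m_{\lambda} \, dy$ is holomorphic in the right half plane. It satisfies $\re \Phi \geq 0$ by (\ref{repart}), and $\lambda |\Phi(\lambda)| \leq M$ for $\lambda > 0$ by (\ref{l1}). The Herglotz representation theorem says that any function with these properties has the form
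$$\Phi(\lambda) = \int_{\mathbf{R}} \frac{d\nu(\tau)}{\lambda + i \tau}, \qquad \nu \geq 0, \quad \nu(\mathbf{R}) \leq M.$$
For real $\lambda$ we get $P_{\lambda} = -\im \Phi(\lambda) = \int \tau (\lambda^{2} + \tau^{2})^{-1} d\nu(\tau)$. Finally,
$$\sum_{k \geq 0} \frac{|\tau|}{(\mu + 1 + 2k)^{2} + \tau^{2}} \leq \frac{1}{2} \int_{0}^{\infty} \frac{|\tau| \, d\lambda}{\lambda^{2} + \tau^{2}} \leq \frac{\pi}{4}. \qquad \Box$$

\section{Local Conservation Laws}
From now on $\lambda \geq 4$ is real. Let
$$X = v' - \lambda v + (\lambda^{2} - 2|v|^{2}) m + (\bar{v}' + \lambda \bar{v}) m^{2}, \qquad J = |v|^{2} - (\bar{v}' + \lambda \bar{v}) m.$$
For the cubic equation on the line one would have $m_{t} = iX$. Here we define $\varepsilon$ by $m_{t} = i w (X + \varepsilon)$. By Lemma \ref{exist}, $\varepsilon = O(e^{y})$ as $y \to -\infty$.

\begin{proposition}\label{laws}
The function $\varepsilon$ satisfies
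\begin{equation}\label{eps}
(\mathcal{L} - 2) \varepsilon = (1 - 2\lambda) v + 2 \lambda^{2} m - 4 |v|^{2} m + (1 + 2 \lambda) \bar{v} m^{2}.
\end{equation}
With $j = 2(1 + \rho) p$ and $\Pi = \re J$,
\begin{equation}\label{cons}
\rho_{t} + (w j)' = w F_{1}, \qquad p_{t} + (w \Pi)' = w F_{2},
\end{equation}
where
$$F_{1} = -4 (1 + \rho) p - 2 (1 + \rho)^{2} \im(\bar{m} \varepsilon), \qquad F_{2} = \re \big( \bar{v} \, [(2 \lambda + 1) m - 2 v - \varepsilon] \big).$$
\end{proposition}

\noindent \emph{Proof:} Let $H = v'' - 2|v|^{2} v$. We first check the three identities
\begin{equation}\label{three}
\mathcal{L} X = H + \bar{H} m^{2}, \qquad \bar{v} X - \bar{H} m = J', \qquad 2 (1 + \rho)^{2} \im(\bar{m} X) = j'.
\end{equation}
For any functions $\alpha$, $\beta$, $\gamma$, equation (\ref{ric}) gives
$$\mathcal{L}(\alpha + \beta m + \gamma m^{2}) = (\alpha' + \lambda \alpha + \beta v) + (\beta' + 2 \alpha \bar{v} + 2 \gamma v) m + (\gamma' - \lambda \gamma + \beta \bar{v}) m^{2}.$$
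For the coefficients of $X$ the three brackets are $H$, $0$ and $\bar{H}$. This is the first identity. Both sides of the second are equal to
$$\bar{v} v' - \bar{v}'' m - \lambda |v|^{2} + \lambda^{2} \bar{v} m + (\bar{v}' + \lambda \bar{v}) \bar{v} m^{2}.$$
For the third, note that
$$\im(\bar{m} X) = (1 - |m|^{2}) \im(v' \bar{m}) - \lambda (1 + |m|^{2}) p, \qquad p' = \im(v' \bar{m}) - (\lambda + 2a) p.$$
By (\ref{rho}), both sides are then equal to $2(1 + \rho)[\im(v' \bar{m}) - \lambda(1 + 2 \rho) p]$.

Since $\mathcal{L}(w f) = w (\mathcal{L} - 2) f$, equations (\ref{veq}), (\ref{mt}) and (\ref{three}) give
$$(\mathcal{L} - 2)(X + \varepsilon) = \mathcal{L} X - 2(v' + \bar{v}' m^{2}) + v + \bar{v} m^{2}.$$
This is (\ref{eps}). Next,
$$\rho_{t} = 2 (1 + \rho)^{2} \re(\bar{m} m_{t}) = -w j' - 2 w (1 + \rho)^{2} \im(\bar{m} \varepsilon),$$
and $w j' = (wj)' + 2wj$. This is the first law in (\ref{cons}). Finally,
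$$\partial_{t}(\bar{v} m) = i w (J' + 2 \bar{v}' m - \bar{v} m + \bar{v} \varepsilon) = i (w J)' + i w \bar{v} \, [2 v - (2 \lambda + 1) m + \varepsilon].$$
As $p = -\im(\bar{v} m)$, the second law follows. $\Box$\vspace{5mm}

\noindent The next identity provides the positive terms in the interaction estimate. It needs no smallness of $v$.

\begin{lemma}\label{pos}
Let $b = a - \lambda \rho$. Then $|(|m|^{2})'| \leq 2|b|$ and
\begin{equation}\label{posid}
\rho \Pi - p j = \lambda^{2} \rho^{3} + \rho p^{2} + (4 + 3 \rho) b^{2} - (\rho b)'.
\end{equation}
\end{lemma}

\noindent \emph{Proof:} By (\ref{rho}), $\rho' = 2(1 + \rho) b$, so $(|m|^{2})' = 2b/(1 + \rho)$. By (\ref{ric}), $a' = \re(\bar{v}' m) + |v|^{2} - \lambda a - a^{2} + p^{2}$. Therefore
$$\Pi = 2|v|^{2} - 2 \lambda a - a^{2} + p^{2} - a'.$$
Since $\rho |v|^{2} = (1 + \rho)(a^{2} + p^{2})$, it follows that
$$\rho \Pi - p j = (2 + \rho) a^{2} - 2 \lambda \rho a + \rho p^{2} - \rho a'.$$
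Substituting $a = b + \lambda \rho$ gives
$$\aligned
(2 + \rho) a^{2} - 2 \lambda \rho a &= (2 + \rho) b^{2} + 2 \lambda \rho (1 + \rho) b + \lambda^{2} \rho^{3}, \\
-\rho a' &= 2 (1 + \rho) b^{2} - 2 \lambda \rho (1 + \rho) b - (\rho b)'.
\endaligned$$
Adding these proves (\ref{posid}). $\Box$\vspace{5mm}

\noindent We now separate the parts of $F_{1}$ and $F_{2}$ that are quadratic in $v$. Define
$$m_{0} = R_{\lambda} v, \qquad h = v - (\lambda + 1) m_{0}, \qquad g = R_{\lambda - 2} h, \qquad \varepsilon_{0} = -m_{0} - 2(\lambda - 1) g.$$
Then $\varepsilon_{0}' + (\lambda - 2) \varepsilon_{0} = (1 - 2 \lambda) v + 2 \lambda^{2} m_{0}$. By (\ref{ric}) and (\ref{eps}), the remainders $n = m - m_{0}$ and $d = \varepsilon - \varepsilon_{0}$ satisfy
\begin{equation}\label{neq}
n' + \lambda n = -\bar{v} m^{2},
\end{equation}
\begin{equation}\label{deq}
(\mathcal{L} - 2) d = G, \qquad G = 2 \lambda^{2} n - 4 |v|^{2} m + (1 + 2 \lambda) \bar{v} m^{2} - 2 \bar{v} m \varepsilon_{0}.
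\end{equation}
The quadratic parts are
$$F_{1}^{0} = -4 \im(v \bar{m}_{0}) - 2 \im(\bar{m}_{0} \varepsilon_{0}), \qquad F_{2}^{0} = \re \big( \bar{v} \, [(2 \lambda + 1) m_{0} - 2 v - \varepsilon_{0}] \big).$$
In terms of $q$,
\begin{equation}\label{hq}
h = e^{y} R_{\lambda + 1} q', \qquad g = e^{y} R_{\lambda - 1} R_{\lambda + 1} q'.
\end{equation}

All of these functions are bounded as $y \to +\infty$. As $y \to -\infty$, (\ref{neq})--(\ref{hq}) show that $h$, $g$, $n$ and $d$ are $O(e^{3y})$. Hence so is $v - (\lambda + 1) m$, and $p$, $j$, $\Pi$ and $\rho b$ are $O(e^{4y})$. For this reason no boundary terms appear when we integrate by parts below.

\begin{lemma}\label{quad}
Let $K_{\mu}(t) = \mu \int |R_{\mu} q'|^{2} dy$. Then $(\lambda + 1) \| h \|_{2}^{2} = K_{\lambda + 1}$, and
\begin{equation}\label{quadloc}
\aligned
w F_{1}^{0} &= 4 w \im(\bar{h} g) - 4 \big( w \im(\bar{m}_{0} g) \big)', \\
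w F_{2}^{0} &= 2 w \re \big( \bar{h} (2 \lambda g - h) \big) - 2 (\lambda + 1) \big( w \re(\bar{m}_{0} g) \big)',
\endaligned
\end{equation}
\begin{equation}\label{tele}
\int F_{2}^{0} \, w \, dy = K_{\lambda - 1} - K_{\lambda + 1}.
\end{equation}
\end{lemma}

\noindent \emph{Proof:} The first claim follows from (\ref{hq}). Write $Df = f' - f$, so that $(w \bar{f}_{1} f_{2})' = w (\overline{D f_{1}} f_{2} + \bar{f}_{1} D f_{2})$. We have $D m_{0} = h$ and $D g = h - (\lambda - 1) g$. The definitions then give
$$F_{1}^{0} = -4 \im(\bar{m}_{0} Dg), \qquad F_{2}^{0} = -2 \re(\bar{v} Dg).$$
The product rule and $v = h + (\lambda + 1) m_{0}$ yield (\ref{quadloc}). Since $Dv = e^{y} q'$,
$$\int F_{2}^{0} \, w \, dy = 2 \re \int \bar{q}' R_{\lambda - 1} R_{\lambda + 1} q' \, dy = \re \int \bar{q}' (R_{\lambda - 1} - R_{\lambda + 1}) q' \, dy.$$
Writing $q' = (\partial_{y} + \mu) R_{\mu} q'$ shows that $\re \int \bar{q}' R_{\mu} q' \, dy = K_{\mu}$. This proves (\ref{tele}). $\Box$

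\begin{lemma}\label{rem}
Let $V = \| v \|_{4}$ and
$$\delta_{\lambda} = \| h \|_{4} + \| v m \|_{4} + \lambda^{-1} V.$$
Then $\delta_{\lambda} \lesssim V$, and
\begin{equation}\label{crude}
\| n \|_{2} \leq \lambda^{-2} V^{2}, \qquad \| F_{1} - F_{1}^{0} \|_{1} \lesssim \lambda^{-3} V^{4}, \qquad \| F_{2} - F_{2}^{0} \|_{1} \lesssim \lambda^{-2} V^{4},
\end{equation}
\begin{equation}\label{fine}
\int (F_{2} - F_{2}^{0}) \, w \, dy = 2 \lambda^{-2} V^{4} + O(\lambda^{-2} \delta_{\lambda} V^{3}).
\end{equation}
\end{lemma}

\noindent \emph{Proof:} By (\ref{res}) and Lemma \ref{basic},
$$\| m_{0} \|_{4} + \| m \|_{4} + \| \sigma \|_{4} \lesssim \lambda^{-1} V, \qquad \| \varepsilon_{0} \|_{4} \lesssim \delta_{\lambda} \lesssim V.$$
Since $n = -R_{\lambda}(\bar{v} m^{2})$ and $|m| < 1$,
\begin{equation}\label{nbound}
\| n \|_{4/3} \leq \lambda^{-3} V^{3}, \qquad \| n \|_{2} \leq \lambda^{-2} V^{2}, \qquad \| n \|_{4} \leq \lambda^{-1} \delta_{\lambda}.
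\end{equation}
As $\rho \leq \sigma$ and $(1 + \rho)|m| = \sigma$,
$$(1 + \rho) |G| \lesssim \lambda^{2} (1 + \sigma) |n| + \sigma |v| \, (|v| + \lambda |m| + |\varepsilon_{0}|).$$
H{\"o}lder's inequality gives $\| (1 + \rho) G \|_{4/3} \lesssim \lambda^{-1} V^{3}$. By (\ref{rho}) and (\ref{deq}), the function $\tilde{d} = (1 + \rho) d$ solves
$$\tilde{d}' + (\lambda - 2 + 2 \lambda \rho - 2 i p) \tilde{d} = (1 + \rho) G.$$
The coefficient has real part at least $\lambda - 2$. Thus $|\tilde{d}| \leq R_{\lambda - 2}((1 + \rho)|G|)$, and
\begin{equation}\label{dbound}
\| d \|_{4/3} \leq \| \tilde{d} \|_{4/3} \lesssim \lambda^{-2} V^{3}.
\end{equation}
Now
$$\aligned
F_{2} - F_{2}^{0} &= \re \big( \bar{v} \, [(2 \lambda + 1) n - d] \big), \\
F_{1} - F_{1}^{0} &= -4 \rho p - 4 \im(v \bar{n}) - 2 \im \big[ (1 + \rho)^{2} \bar{m} d + \rho (2 + \rho) \bar{m} \varepsilon_{0} + \bar{n} \varepsilon_{0} \big].
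\endaligned$$
Because $\rho \leq \sigma^{2}$, the second line is $O((\sigma^{3} + |n|)(|v| + |\varepsilon_{0}|) + \sigma |\tilde{d}|)$. So (\ref{crude}) follows from (\ref{nbound}) and (\ref{dbound}).

To prove (\ref{fine}), note that $\lambda m - v = \lambda n - h - m_{0}$. With (\ref{nbound}) and (\ref{ric}) this gives
\begin{equation}\label{close}
\| \lambda m - v \|_{4} + \| m' \|_{4} + \| m \|_{4} \lesssim \delta_{\lambda}.
\end{equation}
Multiply (\ref{neq}) and (\ref{deq}) by $\bar{m} w$ and integrate by parts:
$$\aligned
\int n \, [(\lambda + 2) \bar{m} - \bar{m}'] \, w \, dy &= -\int \bar{v} m |m|^{2} \, w \, dy, \\
\int d \, [\lambda \bar{m} - \bar{m}' + 2 \bar{v} |m|^{2}] \, w \, dy &= \int \bar{m} G \, w \, dy.
\endaligned$$
Both square brackets differ from $\bar{v}$ by $O(\delta_{\lambda})$ in the norm $\| \cdot \|_{4}$. By (\ref{nbound}) and (\ref{close}), the first line gives
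\begin{equation}\label{vn}
\int \bar{v} n \, w \, dy = -\lambda^{-3} V^{4} + O(\lambda^{-3} \delta_{\lambda} V^{3}).
\end{equation}
On the right side of the second line, replace $m$ by $v/\lambda$ using (\ref{close}), and apply (\ref{vn}) and $\| \varepsilon_{0} \|_{4} \lesssim \delta_{\lambda}$. Up to errors $O(\lambda^{-2} \delta_{\lambda} V^{3})$, the four terms of $G$ contribute $-2$, $-4$, $2$ and $0$ times $\lambda^{-2} V^{4}$. By (\ref{dbound}),
$$\int \bar{v} d \, w \, dy = -4 \lambda^{-2} V^{4} + O(\lambda^{-2} \delta_{\lambda} V^{3}).$$
Inserting this and (\ref{vn}) into the formula for $F_{2} - F_{2}^{0}$ proves (\ref{fine}). $\Box$

\section{Almost Morawetz Inequalities}
Fix a compact time interval $I$, and put
$$S = \int_{I} \| v \|_{4}^{4} \, dt < \infty, \qquad B_{\lambda} = \lambda M + S.$$
The first estimate is a truncated virial identity. Its boundary terms involve only the mass.

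\begin{proposition}\label{virial}
For $\mu \geq 4$,
\begin{equation}\label{vir}
\mu \int_{I} K_{\mu} \, dt + S \lesssim \mu M + \sup_{\lambda \geq \mu} \int_{I} \delta_{\lambda}^{4} \, dt.
\end{equation}
For $\lambda \geq 4$,
\begin{equation}\label{flux}
\int_{I} \big( \| h \|_{2}^{2} + \| v - (\lambda + 1) m \|_{2}^{2} \big) dt \lesssim \lambda^{-2} B_{\lambda}.
\end{equation}
\end{proposition}

\noindent \emph{Proof:} Integrate the second law in (\ref{cons}) over $y$. By (\ref{tele}) and (\ref{fine}),
$$\frac{d}{dt} P_{\lambda} = K_{\lambda - 1} - K_{\lambda + 1} + 2 \lambda^{-2} V^{4} + O(\lambda^{-2} \delta_{\lambda} V^{3}).$$
By Young's inequality the last two terms add up to at least $\lambda^{-2}(V^{4} - C \delta_{\lambda}^{4})$. Integrate over $I$ and sum over $\lambda = \mu + 1 + 2k$, $k \geq 0$. The left side is at most $\pi M/2$ by Lemma \ref{sum}. The terms $K_{\lambda - 1} - K_{\lambda + 1}$ telescope to $K_{\mu}$, because $K_{\lambda} \leq \lambda^{-1} \int |q'|^{2} dy \to 0$ uniformly on $I$. Since $\sum_{k} (\mu + 1 + 2k)^{-2} \sim \mu^{-1}$, this proves (\ref{vir}).

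Now take $\mu = \lambda + 1$ in (\ref{vir}). The supremum is $O(S)$ by Lemma \ref{rem}, so Lemma \ref{quad} gives the bound for $h$ in (\ref{flux}). The other bound follows from $v - (\lambda + 1) m = h - (\lambda + 1) n$ and (\ref{crude}). $\Box$\vspace{5mm}

\noindent The error term in (\ref{vir}) is small unless $v$ concentrates, that is, unless $u$ concentrates on thin rings. The second estimate limits the time for which this can happen.

\begin{proposition}\label{inter}
Suppose that $M \geq 1$ and $S \leq M^{2}$. Then for $\lambda \geq 4$,
\begin{equation}\label{l6}
\int_{I} \| \lambda m \|_{6}^{6} \, dt \lesssim M B_{\lambda}, \qquad \int_{I} \| \lambda m \|_{8}^{8} \, dt \lesssim M^{3} B_{\lambda}.
\end{equation}
\end{proposition}

\noindent \emph{Proof:} Moving the derivatives in (\ref{quadloc}) to the left side of (\ref{cons}) gives
$$\rho_{t} + (w \tilde{j})' = w \tilde{F}_{1}, \qquad p_{t} + (w \tilde{\Pi})' = w \tilde{F}_{2},$$
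where
$$\aligned
\tilde{j} &= j + 4 \im(\bar{m}_{0} g), & \quad \tilde{F}_{1} &= 4 \im(\bar{h} g) + F_{1} - F_{1}^{0}, \\
\tilde{\Pi} &= \Pi + 2 (\lambda + 1) \re(\bar{m}_{0} g), & \quad \tilde{F}_{2} &= 2 \re \big( \bar{h} (2 \lambda g - h) \big) + F_{2} - F_{2}^{0}.
\endaligned$$
By (\ref{res}), $\| g \|_{2} \lesssim \lambda^{-1} \| h \|_{2}$. So (\ref{crude}) and (\ref{flux}) imply
\begin{equation}\label{src}
\int_{I} \| \tilde{F}_{1} \|_{1} \, dt \lesssim \lambda^{-3} B_{\lambda}, \qquad \int_{I} \| \tilde{F}_{2} \|_{1} \, dt \lesssim \lambda^{-2} B_{\lambda}.
\end{equation}

Consider the interaction functional
$$\mathcal{I}(t) = \iint \mathrm{sgn}(y - z) \, p(t,y) \, \rho(t,z) \, dy \, dz.$$
By (\ref{l1}), $|\mathcal{I}| \leq \lambda^{-3} M^{2}$ and
$$\frac{d\mathcal{I}}{dt} = 2 \int (\rho \tilde{\Pi} - p \tilde{j}) \, w \, dy + O \Big( \frac{M}{\lambda} \| \tilde{F}_{1} \|_{1} + \frac{M}{\lambda^{2}} \| \tilde{F}_{2} \|_{1} \Big).$$
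With (\ref{src}), this yields
\begin{equation}\label{intmain}
\int_{I} \int (\rho \tilde{\Pi} - p \tilde{j}) \, w \, dy \, dt \lesssim \lambda^{-4} M B_{\lambda}.
\end{equation}

We claim that the tildes in (\ref{intmain}) can be removed. By Lemma \ref{basic},
\begin{equation}\label{rho2}
\int_{I} \| \rho \|_{2}^{2} \, dt \leq \int_{I} \| \sigma \|_{4}^{4} \, dt \leq \lambda^{-4} S.
\end{equation}
By (\ref{l1}), (\ref{flux}) and (\ref{rho2}), the contribution of $\rho (\tilde{\Pi} - \Pi)$ is at most a constant times
$$\int_{I} \| m_{0} \|_{\infty} \| \rho \|_{2} \| h \|_{2} \, dt \lesssim \lambda^{-4} (\lambda M)^{1/2} S^{1/2} B_{\lambda}^{1/2} \leq \lambda^{-4} M B_{\lambda}.$$
The last step uses $\lambda M \leq B_{\lambda}$ and $S \leq M^{2}$. Since $|p| \leq |m| \, |v - (\lambda + 1) m|$, the contribution of $p (\tilde{j} - j)$ is at most a constant times
$$\int_{I} \| m \|_{\infty} \| m_{0} \|_{\infty} \| v - (\lambda + 1) m \|_{2} \| g \|_{2} \, dt \lesssim \lambda^{-4} M B_{\lambda}.$$
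This proves the claim.

Now apply Lemma \ref{pos}. For its last term,
$$-\int (\rho b)' \, w \, dy = -2 \int \rho b \, w \, dy \geq -\| b \|_{2}^{2} - \| \rho \|_{2}^{2}.$$
Using (\ref{rho2}) once more, we arrive at
$$\int_{I} \big( \lambda^{2} \| \rho \|_{3}^{3} + \| b \|_{2}^{2} + \| \rho \|_{2}^{2} \big) dt \lesssim \lambda^{-4} M B_{\lambda}.$$
Let $f = |\lambda m|^{2}$. Then $f \leq \lambda^{2} \rho$ and $|f'| \leq 2 \lambda^{2} |b|$, so
\begin{equation}\label{fbound}
\int_{I} \big( \| f \|_{3}^{3} + \| f' \|_{2}^{2} + \| f \|_{2}^{2} \big) dt \lesssim M B_{\lambda}.
\end{equation}
This contains the first bound in (\ref{l6}).

For the second, $\int f \, dy \leq M$ by (\ref{l1}). On each interval $Y$ of length one, the Gagliardo--Nirenberg inequality gives
$$\int_{Y} f^{4} dy \lesssim \Big( \int_{Y} f \, dy \Big)^{2} \int_{Y} (|f'|^{2} + f^{2}) \, dy \leq M^{2} \int_{Y} (|f'|^{2} + f^{2}) \, dy.$$
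The weight $w$ varies by a bounded factor on $Y$. Summing over a partition of $\mathbf{R}$ therefore gives $\| f \|_{4}^{4} \lesssim M^{2} (\| f' \|_{2}^{2} + \| f \|_{2}^{2})$, and (\ref{fbound}) completes the proof. $\Box$

\section{Proof of Theorem \ref{main}}
Let $M \geq 4$, and assume for the moment that
\begin{equation}\label{boot}
S \leq M^{2}.
\end{equation}

\noindent \emph{Step 1: large values of $v$.} For $A \geq 2 M^{1/2}$, let $\omega(A)$ be the measure of the set $\{ (t,y) \in I \times \mathbf{R} : |v| > A \}$ with respect to $w \, dy \, dt$. At each point of this set, either $|v - (\lambda + 1) m|$ or $(\lambda + 1)|m|$ exceeds $A/2$. By (\ref{flux}), (\ref{l6}) and Chebyshev's inequality, for every $\lambda \geq 4$,
$$\omega(A) \lesssim (\lambda M + S) \Big( \frac{1}{\lambda^{2} A^{2}} + \min \Big( \frac{M}{A^{6}}, \frac{M^{3}}{A^{8}} \Big) \Big).$$
Take $\lambda = A^{2} M^{-1/2}$ if $A \leq M$, and $\lambda = A^{3} M^{-3/2}$ if $A > M$. In both cases $\lambda \geq 4$, and
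$$\omega(A) \lesssim \frac{M^{3/2}}{A^{4}} \min \Big( 1, \frac{M}{A} \Big) + \frac{M S}{A^{6}}.$$
Let $v_{A} = v \mathbf{1}_{|v| > A}$. Then
\begin{equation}\label{large}
\int_{I} \| v_{A} \|_{4}^{4} \, dt = A^{4} \omega(A) + 4 \int_{A}^{\infty} \alpha^{3} \omega(\alpha) \, d\alpha \lesssim M^{3/2} \log M + \frac{M}{A^{2}} S.
\end{equation}

\noindent \emph{Step 2: the error term in (\ref{vir}).} Since $|m| < 1$ and $\| m \|_{4} \leq V/\lambda$,
$$\| v m \|_{4}^{4} \leq \| v_{A} \|_{4}^{4} + A^{4} \lambda^{-4} V^{4}.$$
Next, $h = Tv$, where $T = 1 - (\lambda + 1) R_{\lambda}$. By (\ref{res}), $T$ has norm at most $3$ with respect to $\| \cdot \|_{4}$ and $\| \cdot \|_{\infty}$. In particular $|T(v - v_{A})| \leq 3A$, so $|h| \leq 2 |T v_{A}|$ wherever $|h| \geq 6A$. Hence
$$\| h \|_{4}^{4} \lesssim \| v_{A} \|_{4}^{4} + A^{2} \| h \|_{2}^{2}.$$
Let $N \geq 2$, and take $A = N M^{1/2}$ and $\mu = N^{2} M^{1/2}$. By (\ref{flux}) and (\ref{large}), for all $\lambda \geq \mu$,
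\begin{equation}\label{delta}
\aligned
\int_{I} \delta_{\lambda}^{4} \, dt &\lesssim M^{3/2} \log M + \frac{M}{A^{2}} S + \frac{A^{2}}{\lambda^{2}} (\lambda M + S) + \frac{A^{4}}{\lambda^{4}} S \\
&\lesssim M^{3/2} \log M + N^{-2} S.
\endaligned
\end{equation}

\noindent \emph{Step 3: the continuity argument.} Insert (\ref{delta}) into (\ref{vir}) and discard $K_{\mu} \geq 0$:
$$S \leq C \big( N^{2} M^{3/2} + M^{3/2} \log M + N^{-2} S \big).$$
Fix $N$ so large that $C N^{-2} \leq 1/2$. We have then shown that (\ref{boot}) implies
\begin{equation}\label{improved}
S \leq C_{0} M^{3/2} \log M,
\end{equation}
where $C_{0}$ is absolute. Choose $M_{0} \geq 4$ so that the right side of (\ref{improved}) is at most $M^{2}/2$ for all $M \geq M_{0}$. Take $I = [-t_{0}, t_{0}]$. Then $S$ is continuous in $t_{0}$ and vanishes at $t_{0} = 0$. For $M \geq M_{0}$ it takes no value in $(M^{2}/2, M^{2}]$, so (\ref{boot}) and (\ref{improved}) hold for every $t_{0}$.

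By (\ref{norms}), this proves (\ref{bound}) for radial Schwartz data when $M \geq M_{0}$. Since $M$ is only an upper bound for the mass, the range $2 \leq M \leq M_{0}$ follows after increasing $C$.\vspace{5mm}

\noindent \emph{Step 4: data in $L^{2}$.} Let $u$ and $\tilde{u}$ be solutions with radial Schwartz data of mass at most $M$. By (\ref{bound}), $\mathbf{R}$ can be divided into $O(M^{3/2} \log M)$ intervals on which both have small $L^{4}_{t,x}$ norm. On each interval apply the Strichartz estimate to $u - \tilde{u}$, placing the nonlinearity in $L^{4/3}_{t,x}$. This gives
$$\| u - \tilde{u} \|_{L^{\infty}_{t} L^{2}_{x}} + \| u - \tilde{u} \|_{L^{4}_{t,x}} \leq \exp(C M^{3/2} \log M) \, \| u(0) - \tilde{u}(0) \|_{L^{2}}.$$
Given a radial $u_{0} \in L^{2}$ of mass at most $M$, approximate it by radial Schwartz functions of mass at most $M$. The corresponding solutions converge in $C_{t} L^{2}_{x} \cap L^{4}_{t,x}(\mathbf{R} \times \mathbf{R}^{2})$. Their limit is a global solution of (\ref{nls}) that satisfies (\ref{bound}), and by uniqueness it is the maximal solution. The lower bound for $\mathcal{S}(M)$ is Proposition \ref{lower}. $\Box$

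\begin{thebibliography}{99}

\bibitem{B} J. Bourgain. Refinements of Strichartz' inequality and applications to 2D-NLS with critical nonlinearity. \emph{Int. Math. Res. Not.}, 1998.

\bibitem{CW} T. Cazenave and F. B. Weissler. The Cauchy problem for the critical nonlinear Schr{\"o}dinger equation in $H^{s}$. \emph{Nonlinear Anal.} 14, 1990.

\bibitem{CGT1} J. Colliander, M. Grillakis and N. Tzirakis. Improved interaction Morawetz inequalities for the cubic nonlinear Schr{\"o}dinger equation on $\mathbf{R}^{2}$. \emph{Int. Math. Res. Not.}, 2007.

\bibitem{CGT2} J. Colliander, M. Grillakis and N. Tzirakis. Tensor products and correlation estimates with applications to nonlinear Schr{\"o}dinger equations. \emph{Comm. Pure Appl. Math.} 62, 2009.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao. Almost conservation laws and global rough solutions to a nonlinear Schr{\"o}dinger equation. \emph{Math. Res. Lett.} 9, 2002.

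\bibitem{CR} J. Colliander and T. Roy. Bootstrapped Morawetz estimates and resonant decomposition for low regularity global solutions of cubic NLS on $\mathbf{R}^{2}$. \emph{Commun. Pure Appl. Anal.} 10, 2011.

\bibitem{D1} B. Dodson. Improved almost Morawetz estimates for the cubic nonlinear Schr{\"o}dinger equation. \emph{Commun. Pure Appl. Anal.} 10, 2011.

\bibitem{D2} B. Dodson. Global well-posedness and scattering for the defocusing, $L^{2}$-critical, nonlinear Schr{\"o}dinger equation when $d = 2$. \emph{Duke Math. J.} 165, 2016.

\bibitem{HKV} B. Harrop-Griffiths, R. Killip and M. Visan. Sharp well-posedness for the cubic NLS and mKdV in $H^{s}(\mathbf{R})$. \emph{Forum Math. Pi} 12, 2024.

\bibitem{KTV} R. Killip, T. Tao and M. Visan. The cubic nonlinear Schr{\"o}dinger equation in two dimensions with radial data. \emph{J. Eur. Math. Soc.} 11, 2009.

\bibitem{KVZ} R. Killip, M. Visan and X. Zhang. Low regularity conservation laws for integrable PDE. \emph{Geom. Funct. Anal.} 28, 2018.

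\bibitem{KT} H. Koch and D. Tataru. Conserved energies for the cubic nonlinear Schr{\"o}dinger equation in one dimension. \emph{Duke Math. J.} 167, 2018.

\bibitem{PV} F. Planchon and L. Vega. Bilinear virial identities and applications. \emph{Ann. Sci. {\'E}c. Norm. Sup{\'e}r.} 42, 2009.

\bibitem{S} A. Soffer. Monotonic local decay estimates. Preprint, 2011.

\bibitem{T} T. Tao. Global well-posedness and scattering for the higher-dimensional energy-critical nonlinear Schr{\"o}dinger equation for radial data. \emph{New York J. Math.} 11, 2005.

\bibitem{W} J. Wang. A new proof of global well-posedness for the mass-critical nonlinear Schr{\"o}dinger equation and its extension to Hamiltonian systems. arXiv:2611.41180, 2026.

\bibitem{ZS} V. E. Zakharov and A. B. Shabat. Interaction between solitons in a stable medium. \emph{Soviet Phys. JETP} 37, 1973.

\end{thebibliography}
\end{document}
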